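# Accelerated Counting of Linear Extensions with an Inertial Sampler

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that approximates the number of linear extensions of any $n$-element partial order to relative error $\varepsilon$ in $\tilde O(n^2/\varepsilon^2)$ operations. Since $\Omega(n^2)$ order queries are necessary, this settles the dependence on $n$ up to logarithmic factors. The published bounds known to us are at least cubic. The algorithm cools the order polytope by convex potentials. It samples with an inertial chain in which a blocked coordinate passes its motion on to the coordinate that blocks it. A square-root estimate for this chain controls both the cooling schedule and the cost of detecting collisions. As a result, the part of the schedule that needs $F$ samples obtains each of them in $\tilde O(n^2/F)$ operations.

## 1 Introduction

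This paper concerns the number $e(P)$ of total orders that extend a partial order $P=([n],\prec)$. By Stanley's formula [21],

$$e(P)=n!\,\operatorname{vol}(K_0),\qquad K_0=\{x\in[0,1]^n:\ x_k\le x_j\text{ whenever }k\prec j\}.$$

This number arises in sorting, rank tests and the learning of graphical models. Computing it is #P-complete [6], but it can be approximated in randomized polynomial time [10, 15]. The optimal exponent of $n$ has remained open. One nearly uniform extension can now be drawn in $\tilde O(n^2)$ time [23]. Annealing estimators, however, use about $n$ samples or more. To count in quadratic time we have to make most of these samples much cheaper.

One motivation is the speedup achieved by the inertial Langevin algorithm of Falk, Habring, Griesbacher and Pock [13]. If the smallest curvature is $m$, their sampler keeps its direction of motion for a time of order $m^{-1/2}$. For Gaussian targets they show that this replaces the condition number $\kappa$ by $\sqrt\kappa$. Our chain has a similar square-root gain. In $K_0$, an elastic collision exchanges the velocities of two coordinates. When only one coordinate moves, the rule is

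$$\text{raise }x_k\text{ until it meets some }x_j\text{ with }j\succ k,\quad\text{then stop }x_k\text{ and raise }x_j,\quad\text{and so on.}\tag{1.1}$$

Such moves are known as event chains [5]. We run them over distances up to about $m^{-1/2}$, where $m$ is the curvature met on the way.

The following heuristic, which no proof relies on, shows why the square root matters. Let $P$ be a total order, and confine each coordinate with curvature $m=n^2/\kappa$. This costs free energy about $n/\sqrt\kappa$, so annealing needs about that many samples. A sample takes $n\kappa$ single-site moves, but only $n\sqrt\kappa$ inertial collisions. With inertia the product is $n^2$ for every $\kappa$.

For a general poset we must also decide where to confine, and finding a single collision may take $n$ comparisons. We solve both problems with the same potentials.

**Contributions.**

1. We approximate $e(P)$ in $\tilde O(n^2/\varepsilon^2)$ operations for every poset, which is optimal in $n$ up to logarithms (Theorem 3.1).
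2. We show that the inertial chain relaxes in $\tilde O(n)$ steps in the presence of walls and convex potentials (Theorem 3.3).
3. We construct a cooling schedule along which a step at free energy $F$ takes $\tilde O(n/F)$ operations, however dense the order is (Propositions 3.8 and 3.9).

## 2 Notation, Preliminaries, and Assumptions

Let $n\ge2$ and $0<\varepsilon\le1/4$. The relation $\prec$ is given by a table or a constant-time oracle. We count operations on a real RAM in which arithmetic, rounding, square roots, $\exp$, $\log$, $\operatorname{erf}$, and uniform and Gaussian variates have unit cost. Put

$$\ell=\lceil C_0\log(n/\varepsilon)\rceil,\qquad\delta=e^{-\ell}.$$

The notation $\tilde O$ hides powers of $\ell$. The letter $C$ and the constants in $O(\cdot)$ are absolute and independent of $C_0$. We choose $C_0$ last, so large that $\ell$ exceeds these constants and every fixed polynomial in $n,1/\varepsilon,\ell$ occurring below is at most $\delta^{-1/8}$. *With high probability* means with failure probability at most $\delta\,\mathrm{poly}(n,\ell)$.

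A *hinge* is a function $c(x-t)_+^2$ or $c(t-x)_+^2$ with $c\ge0$. A *model* consists of order-preserving *walls* $a,b\in[0,1]^n$ and a potential $U(x)=\sum_iU_i(x_i)$, where each $U_i$ is a sum of hinges. It defines

$$K=K_0\cap\prod_i[a_i,b_i],\qquad Z=\int_Ke^{-U},\qquad\pi(dx)=Z^{-1}e^{-U(x)}1_K(x)\,dx.$$

The initial model has $a=0$, $b=1$ and $U=0$, with measure $\pi_0$ and $Z_0=e(P)/n!$. The *free energy* of a model is $F=\log(Z_0/Z)$. Since $U\ge0$ and $\mathrm{KL}(\pi\|\pi_0)=F-\pi(U)$,

$$\pi\le e^F\pi_0,\qquad\pi(U)\le F.\tag{2.1}$$

The *overlap* of a pair $k\prec j$ is $b_k-a_j$. The pair *overlaps* if this is positive. Otherwise the walls imply $x_k\le x_j$.

**Assumption 2.1.** The polytope $K$ has nonempty interior. The walls lie on a grid $g\mathbb Z$, where $g$ is a power of two and $\log(1/g)=O(\ell^2)$. Each $U_i$ has $O(\ell^3)$ hinges with coefficients at most $e^{O(\ell^2)}$. Moreover $U_i\le B$ on $[a_i,b_i]$, for a fixed $B$ with $1\le B=O(\ell^4)$.

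We verify this for all our models in Section 3.4.

A *schedule* is a sequence of models, starting at the initial one, with two kinds of transition.

- A *tilt* adds a sum of hinges $W$ to $U$. By Jensen's inequality it raises $F$ by at most $\pi(W)$.
- A *cut* tightens walls. New walls are rounded outward to the grid. We then replace $a_j$ by $\max_{k\preceq j}a_k$ and $b_k$ by $\min_{j\succeq k}b_j$, which does not change the polytope. A cut is *harmless* if the new polytope has $\pi$-measure at least $1-\sqrt\delta$.

We use Prékopa's theorem that marginals of log-concave functions are log-concave, the Dvoretzky–Kiefer–Wolfowitz inequality, and two further results.

**Fact 2.2** (Wang [23]). *Given a constant-time order oracle and one linear extension, an extension within total variation distance $\delta$ of uniform can be generated in $O(n^2\log(n/\delta))$ operations.*

A topological sort supplies the first extension in $O(n^2)$ operations. Assigning $n$ sorted independent uniform numbers along a uniform extension gives the law $\pi_0$.

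**Fact 2.3** (Bochner–Reilly inequality; see [14, Ch. 3], [16]). *Let $K$ be a convex polytope, $U$ a convex function with Lipschitz gradient, and $\pi\propto e^{-U}1_K$. For $f\in L^2(\pi)$ with $\pi(f)=0$ there is $\omega\in H^1(K;\mathbb R^n)$ with zero normal trace such that*

$$f=-e^{U}\operatorname{div}(e^{-U}\omega),\qquad\pi\big(\|D\omega\|_{\rm HS}^2+\omega^\top\nabla^2U\,\omega\big)\le\pi(f^2).$$

Appendix A recalls how this follows from the smooth case. Finally, *by duality* means by reversing $\prec$ and replacing $x$ with $1-x$.

## 3 Main Results

**Theorem 3.1** (Complexity of counting). *There is a randomized algorithm that uses $\tilde O(n^2/\varepsilon^2)$ operations and, for every $n$-element poset $P$, returns $\hat e$ with $|\hat e-e(P)|\le\varepsilon\,e(P)$ with probability at least $3/4$. Every algorithm with this guarantee makes at least $n(n-1)/4$ order queries in expectation on some input.*

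**Remark 3.2.**

1. Taking medians reduces the failure probability to $p$ at the cost of a factor $O(\log(1/p))$.
2. The same bounds hold for the volumes of the order and chain polytopes, which both equal $e(P)/n!$ [21].

We analyze the chain, build the schedule, and bound the cost of a step. Section 3.4 then proves the theorem.

### 3.1 The Inertial Chain

Fix a model, a point $x\in K$ and an *active* element $i$. Raise $x_i$ by rule (1.1) until the active coordinate reaches its upper wall. Similarly, lower $x_i$ by the dual rule until the active coordinate reaches its lower wall. Outside a null set, the two motions undo each other. They therefore partition $K\times[n]$ into *lines*

$$s\mapsto(x(s),i(s)),\qquad s\in\Gamma,$$

parametrized by the *height* $s=x_{i(s)}(s)$ of the active element. The active elements increase in $P$ along a line. The endpoints of the interval $\Gamma$ are walls, so $g\le|\Gamma|\le1$.

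The values of the $n-1$ inactive coordinates stay fixed along a line; only their labels change. Let $d\Gamma$ be $(n-1)$-dimensional Lebesgue measure on the lower endpoints of lines. The map $(\Gamma,s)\mapsto x(s)$ is piecewise a permutation of coordinates, so

$$\sum_i\int_KH(x,i)\,dx=\int d\Gamma\int_\Gamma H(x(s),i(s))\,ds.\tag{3.1}$$

Let $\phi_i\ge|U_i'|$ be the sum of the absolute derivatives of the hinges of $U_i$. Along a line write

$$\rho(s)=e^{-U(x(s))},\quad u(s)=U_{i(s)}(s),\quad m(s)=U_{i(s)}''(s),\quad\phi(s)=\phi_{i(s)}(s).$$

Applying Cauchy–Schwarz to the sum over hinges gives

$$(\rho'/\rho)^2\le\phi^2\le2um\le2Bm.\tag{3.2}$$

Hence, for every segment $J\subset\Gamma$,

$$|J|\int_Jm\le1/B\quad\Longrightarrow\quad\max_J\rho\le e^{\sqrt2}\min_J\rho\le5\min_J\rho.\tag{3.3}$$

Call $J$ *$r$-admissible* if $|J|\le r$ and $r\int_Jm\le1/B$. Let $\mathcal R=\{4,2,1,\frac12,\dots\}$ consist of $q=O(\ell^2)$ scales, the smallest being below both $g$ and $(72B\sup m)^{-1/2}$.

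> **Inertial chain (IC).** From $x$, choose $i\in[n]$ and $r\in\mathcal R$ uniformly. Put $s=x_i$ and choose $s'$ uniformly in $[s-r,s+r]$. Follow the line through $(x,i)$ from $s$ toward $s'$ for as long as the line continues and the traversed segment is $r$-admissible. Call this segment $J$. If $J$ reaches $s'$, move to $x(s')$ with probability $\min\{1,\rho(s')/\rho(s)\}$. Otherwise stay at $x$.

For fixed $r$, this is a Metropolis kernel on each line. By (3.1), (IC) is reversible for $\pi$. Its Dirichlet form $\mathcal E(f)=\frac12\mathbb E(f(X')-f(X))^2$ equals $(4nqZ)^{-1}\int\mathcal D_\Gamma(f)\,d\Gamma$, where

$$\mathcal D_\Gamma(f)=\sum_{r\in\mathcal R}\frac1r\iint_{[s,s']\ r\text{-admissible}}\big(f(x(s))-f(x(s'))\big)^2\min\{\rho(s),\rho(s')\}\,ds\,ds'.$$

**Theorem 3.3** (Relaxation). *Put $A=CBq^2=O(\ell^8)$. Then $\operatorname{Var}_\pi f\le An\,\mathcal E(f)$ for all $f\in L^2(\pi)$.*

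*Proof.* **Step 1: Reduction to lines.** Assume $\pi(f)=0$, take $\omega$ from Fact 2.3, and put $G(s)=\omega_{i(s)}(x(s))$. The zero normal trace means that $\omega_k=\omega_j$ on a facet $\{x_k=x_j\}$ and that $\omega_i=0$ on the walls of $i$. So on almost every line, $G$ is continuous at collisions and vanishes at both ends. Thus $G\in H_0^1(\Gamma)$, with $G'=\partial_i\omega_i$ for $i=i(s)$. By (3.1),

$$Z\pi(f^2)=-\int d\Gamma\int_\Gamma f\,(\rho G)',\qquad\int d\Gamma\int_\Gamma(G'^2+mG^2)\rho\le Z\pi(f^2).\tag{3.4}$$

It suffices to prove, on each line,

$$\Big(\int_\Gamma f\,(\rho G)'\Big)^2\le CBq\,\mathcal D_\Gamma(f)\int_\Gamma(G'^2+mG^2)\rho.\tag{3.5}$$

Indeed, (3.4) and Cauchy–Schwarz then give the theorem.

**Step 2: A partition of the line.** For an interval $I$, let $3I$ be its concentric triple, intersected with $\Gamma$. Bisect $\Gamma$ repeatedly, stopping at $I$ as soon as

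$$|I|\int_{3I}m\le1/(6B).\tag{3.6}$$

Neighbors in the resulting partition differ in length by a factor of at most two. Otherwise the parent $\hat I'$ of the shorter neighbor $I'$ of $I$ would satisfy $3\hat I'\subset3I$, and hence (3.6).

Let $\chi_I$ be the piecewise linear function that equals $1$ at the center of $I$, equals $0$ at all other centers, and is constant beyond the outermost centers. Then $\sum_I\chi_I=1$, the support of $\chi_I$ lies in $3I$, and $|\chi_I'|\le2/|I|$. With $f_I$ the Lebesgue average of $f$ on $3I$,

$$\int_\Gamma f\,(\rho G)'=\sum_I\int_{3I}(f-f_I)(\rho\chi_IG)'.\tag{3.7}$$

Either $I=\Gamma$, or its parent violates (3.6) and $|I|>(72B\sup m)^{-1/2}$. In both cases there is $r\in\mathcal R$ with $3|I|\le r<6|I|$. Every subsegment of $3I$ is $r$-admissible. For each $r$, the corresponding sets $3I$ have bounded overlap. By (3.3),

$$\sum_I\int_{3I}(f-f_I)^2\rho\le C\,\mathcal D_\Gamma(f).\tag{3.8}$$

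**Step 3: A Hardy inequality.** By (3.2),

$$\frac{((\rho\chi_IG)')^2}{\rho}\le C\big(G'^2+BmG^2+\chi_I'^2G^2\big)\rho.$$

The last term vanishes if $I=\Gamma$. Otherwise the parent $\hat I$ violates (3.6). By continuity there is an interval $I^*$ with $3I\subset I^*\subset3\hat I$ and

$$1/(12B)\le|I|\int_{I^*}m\le1/(6B).$$

Since $|I^*|\le6|I|$, (3.3) applies to $I^*$. For $s,s'\in I^*$ we have $G(s)^2\le2G(s')^2+2|I^*|\int_{I^*}G'^2$. Averaging over $s'$ with weight $m$ gives

$$|I|^{-2}\int_{3I}G^2\rho\le CB\int_{I^*}(G'^2+mG^2)\rho.$$

There are at most $q$ lengths $|I|$, so each point lies in $O(q)$ of the intervals $I^*$. Therefore

$$\sum_I\int_{3I}\frac{((\rho\chi_IG)')^2}{\rho}\le CBq\int_\Gamma(G'^2+mG^2)\rho.$$

Together with (3.7) and (3.8), this proves (3.5). ∎

**Proposition 3.4** (Square-root estimate). *In a step of (IC) started from $\pi$, we have $\mathbb E\int_J\phi\le\sqrt{20F/n}$.*

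*Proof.* By (3.2) and admissibility,

$$\Big(\int_J\phi\Big)^2\le2\int_Jm\int_Ju\le\frac2r\int_Ju.$$

Every $s''\in J$ satisfies $|s''-s|\le r$ and $\rho(s)\le5\rho(s'')$. Use (3.1) and integrate over $s$ first. For each $r$ this gives

$$\mathbb E\,\frac1r\int_Ju\le\frac{10}{nZ}\int d\Gamma\int_\Gamma u\rho=\frac{10\,\pi(U)}n.$$

Now apply (2.1) and Jensen's inequality. ∎

Write $\psi^+_{h,t}(x)=(x-t)_+^2/h^2$ and $\psi^-_{h,t}(x)=(t-x)_+^2/h^2$. A *probe* is a function of one of the forms

$$\sum_{k\in S}\psi^+_{h,t}(x_k)\ \text{ with }b_k\le t+h\text{ on }S,\qquad\sum_{j\in S}\psi^-_{h,t}(x_j)\ \text{ with }a_j\ge t-h\text{ on }S.$$

**Corollary 3.5.** *If the hinges of $U$ include those of $w\sum_\alpha\Phi_\alpha$ for probes $\Phi_\alpha$, then*

$$w\sum_\alpha\operatorname{Var}_\pi\Phi_\alpha\le A\sqrt{5nF}.$$

*Proof.* In one step, a probe changes by at most $\int_J1_{\{i(s)\in S\}}|\psi'(s)|\,ds$. This is at most $1$, because a line passes each height only once. Hence

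$$w\sum_\alpha(\Delta\Phi_\alpha)^2\le w\sum_\alpha|\Delta\Phi_\alpha|\le\int_J\phi.$$

Apply Theorem 3.3 and Proposition 3.4. ∎

### 3.2 The Cooling Schedule

In this subsection we assume access to independent exact samples from the current model. Section 3.4 removes this assumption. The next lemma is proved in Appendix A.

**Lemma 3.6** (Tail bounds).

1. *Let $\Phi\ge0$ be convex, and let $Q_1,Q_3$ be its lower and upper empirical quartiles in $200\ell$ samples. Call $\Phi$ certified if $Q_1>0$ and $Q_3-Q_1\le Q_1/(2\ell)$. With probability at least $1-2\delta$, the following holds: if $\Phi$ is certified then $\pi(\Phi=0)\le\delta$, and otherwise $\pi(\Phi)\le12\ell\sqrt{\operatorname{Var}_\pi\Phi}$.*
2. *If $U_k$ contains $\psi^+_{h,t}$ with weight at least $\Lambda:=64\ell$, there is $z$ with $\pi(|\max(x_k,t)-z|>h/8)\le2\delta$.*
3. *With $\pi$-probability at least $1-\delta^2$, all pairs $k\prec j$ satisfy $x_j-x_k\ge\gamma:=\delta^3g/(n+1)$.*
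4. *Let $Y$ be the distance from $x_i$ to one of its walls. If $\pi(Y\le\eta)>\delta$, then $\pi(Y>\eta\ell/\delta)\le\delta$.*

**Lemma 3.7** (Isolation). *Let $T\subset[n]$. From one sample we can construct $O(\ell^2)$ tilts and cuts with the following properties, with high probability. The cuts are harmless, and afterward no overlapping pair involves an element of $T$. The free energy grows by $O(\ell^3|T|)$ and $\log(1/g)$ grows by $O(\ell)$. Each tilt adds to each $U_i$ at most two hinges, whose sum is $O(\ell)$ on $[a_i,b_i]$.*

*Proof.* We may assume $T\ne\emptyset$. Take $\gamma$ from Lemma 3.6(3), and then replace $g$ by the largest power of two below $\gamma/40$. Draw $x^*\sim\pi$. For $R=1,\frac12,\frac14,\dots$, as long as $R>\gamma/2$, do the following:

- Put $\sigma^2=R^2/(150\ell)$ and draw independent $y_i\sim N(x_i^*,\sigma^2)$ for $i\in T$.
- Tilt by $\sum_{i\in T}(x_i-y_i)^2/(2\sigma^2)$.
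- Cut to $|x_i-y_i|\le R/5$ for $i\in T$.

Finally, for every $k\in T$, impose $x_j\ge b_k$ for $j\succ k$ and $x_j\le a_k$ for $j\prec k$. This removes the overlaps.

By induction, $b_i-a_i\le R$ for $i\in T$ at the start of round $R$, since $2R/5+2g\le R/2$. Each inequality $|x_i^*-y_i|\le R/5$ fails with probability at most $2\delta^3$. If none fails, each added term is at most $108\ell$ on $[a_i,b_i]$. This bounds the potentials and the cost of the tilts.

At a given round, let $\nu$ be the starting measure with the tilts so far applied, but no cuts. By Bayes' rule, $\nu$ is the conditional law of $x^*$ given the observations $y$ so far. Call $x$ *good* if it has the gaps in Lemma 3.6(3) and satisfies all inequalities $|x_i-y_i|\le R/5$ so far. Then

$$\mathbb E\,\nu(\text{not good})=\mathbb P(x^*\text{ is not good})\le2\delta^2.$$

So $\nu(\text{good})\ge1-\delta$, except with probability $2\delta$. Good points survive every cut made so far. This includes the final cut, since $b_k-a_k\le\gamma/2$ at that time. The current measure is $\nu$ conditioned on a set containing the good points, so each cut is harmless. ∎

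We now describe one *stage* of the schedule. It has an integer *budget* $V\in[1,n]$ and the parameters

$$w_*=\frac{(V/n)^{3/2}}{2\cdot10^4\,\ell^4A},\qquad\eta=2^{-5\ell}.$$

The initial model is given the grid $g=2^{-6\ell}$, so $g\le\eta/40$ throughout.

**(S1) Random isolation.** Isolate $V$ independent uniformly chosen elements, using Lemma 3.7.

**(S2) Probing.** Process the *resolutions* $h=1,\,0.9,\,0.9^2,\dots$ as long as $h\ge\eta$. At the start of a resolution, give each element $j$ the knot $t_j\in(h/8)\mathbb Z\cap[a_j+h/8,\,a_j+h/4)$ and the probe

$$\Phi_j=\sum_{k\in S_j}\psi^+_{h,t_j}(x_k),\qquad S_j=\{k\prec j:\ t_j<b_k\le t_j+h\}.$$

Also give each $k$ the dual probe, with knot $t_k'\in(h/8)\mathbb Z\cap(b_k-h/4,\,b_k-h/8]$. These $2n$ probes are initially *live*. For $w=2^{-\ell}w_*,\,2^{1-\ell}w_*,\dots,w_*$, perform the following round, treating dual probes by duality.

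- (a) Tilt by $w$ times the sum of the live probes.
- (b) Draw a sample $x^*$. Whenever the tilt in (a) gave an element $k$ the hinge $\psi^+_{h,t}$ with total weight at least $\Lambda$, *remove* $k$ from all sets $S_j$ with $t_j=t$. For each such $k$ and $t$, list the condition $|\max(x_k,t)-\max(x_k^*,t)|\le h/4$.
- (c) Apply the test of Lemma 3.6(1) to the live probes, with their reduced sets. If $\Phi_j$ is certified, it ceases to be live, and we list the condition $x_j\ge t_j$.
- (d) Impose all listed conditions in one cut.

**(S3) Cleaning.** Draw $x^*$, and let $T$ consist of those $i$ for which $x_i^*$ is within $\eta\ell/\delta$ of $a_i$ or $b_i$. Move both walls of each $i\notin T$ inward by $\eta$. Then isolate $T$.

Apart from drawing samples, a stage takes $\tilde O(n^2)$ operations.

**Proposition 3.8** (One stage). *Suppose a stage starts with $F\le V$. With high probability its cuts are harmless and it ends with $F\le\ell^8V$. Moreover, it assigns to each remaining overlapping pair $k\prec j$ a resolution $h$, knots $t,t'\in(h/8)\mathbb Z$ and a threshold $\tau_{kj}$ with*

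$$t+h/5<\tau_{kj}<t'-h/5,\qquad b_k\le t+h,\qquad a_j\ge t'-h.\tag{3.9}$$

*The following properties and their duals hold in all later models.*

- **(P1)** *Let $(k_1,j_1),\dots,(k_d,j_d)$ be such pairs with the same $(h,t)$. Suppose the $j_p$ are distinct and $k_1\preceq k_p$ for all $p$. Then, for every $k\preceq k_1$ with $b_k>t$, the potential $U_k$ contains $\psi^+_{h,t}$ with weight at least $w_*d$.*
- **(P2)** *If two such pairs $(k_1,j_1)$ and $(k_2,j_2)$ have the same $(h,t')$, then fewer than $3\ell n/V$ elements $i$ satisfy $k_1\prec i\prec j_2$.*

*Proof.* **Step 1: The cuts in (S2).** By Lemma 3.6(2), with high probability each condition listed in (b) fails on a set of measure at most $2\delta$. If $\Phi_j(x)>0$, then $x_j\ge x_k>t_j$ for some $k\in S_j$. So by Lemma 3.6(1), each condition listed in (c) fails on a set of measure at most $\delta$. There are $O(n)$ conditions per round, so the cuts are harmless.

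**Step 2: The free energy in (S2).** We show by induction that each tilt $W$ in (a) has $\pi(W)\le V$ when it is applied. Step (S1) costs $O(\ell^3V)$ and (S2) has $O(\ell^2)$ rounds. Hence $F\le\ell^4V$ for as long as the claim has held.

In the first round of a resolution, $W\le2^{-\ell}\cdot2n^2\le1$. Now consider a round of weight $w$, and let $\pi$ be the measure after its tilt. Sum over the probes that remain live after (c). Lemma 3.6(1), Cauchy–Schwarz and Corollary 3.5 give

$$w\sum\pi(\Phi)\le12\ell\sqrt{2nw}\,\Big(w\sum\operatorname{Var}_\pi\Phi\Big)^{1/2}\le12\ell\sqrt{2nw_*}\,\Big(A\sqrt{5n\ell^4V}\Big)^{1/2}\le\frac V4.$$

The harmless cut in (d) at most doubles this expectation, and the next round doubles the weight. This proves the claim.

**Step 3: Thresholds.** Consider a pair $k\prec j$ whose overlap lies in $(0.9h,h]$ at the start of resolution $h$. Then $k\in S_j$ initially.

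If $\Phi_j$ is certified, the overlap drops to at most $7h/8+g\le0.9h$. Suppose instead that $k$ is removed for the knot $t_j$. After the cut, either $b_k\le t_j+h/2+g$ or $b_k-a_k\le h/2+2g$. Since $a_j\ge a_k$, the overlap is at most $0.9h$ in both cases. The dual statements also hold.

If the overlap still exceeds $0.9h$ at the end of the resolution, we *retire* the pair, unless it is already retired. We give it the data $h$, $t=t_j$, $t'=t_k'$ and $\tau_{kj}=(a_j+b_k)/2$, using the walls from the start of the resolution. For these walls, (3.9) holds and

$$a_j<t<t'<b_k.\tag{3.10}$$

By induction, every unretired pair has overlap at most $h$ when resolution $h$ starts. After (S2), its overlap is below $\eta$.

For (P1), the walls are order-preserving and only ever tighten. So both $k$ and $k_1$ belonged initially to all the sets $S_{j_p}$. Since the pairs were retired, no $\Phi_{j_p}$ was certified and $k_1$ was never removed for the knot $t$. The last round therefore shows that $w_*d<\Lambda$. If $k$ was removed for this knot, it received weight at least $\Lambda$. If not, it received weight at least $w_*d$ in the last round.

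For (P2), with high probability (S1) hits every interval $\{i:k\prec i\prec j\}$ that has at least $3\ell n/V$ elements. An isolated $i$ in such an interval gives $b_k\le a_i\le b_i\le a_j$. But (3.10) shows that $a_{j_2}<t'<b_{k_1}$ held at a time after (S1).

**Step 4: Cleaning.** By Lemma 3.6(4), with high probability $T$ contains every $i$ whose coordinate has probability more than $\delta$ of lying within $\eta$ of a given wall. Moving the other walls is therefore harmless. After (S3), no unretired pair overlaps.

It remains to bound $|T|$. Under $\pi_0$, the unordered coordinates are $n$ independent uniform points. So $N$ specified coordinates lie in specified sets of length at most $\lambda$ with probability at most $(n\lambda)^N$. By (2.1),

$$\mathbb P(|T|\ge N)\le e^F(2n^2\eta\ell/\delta)^N\le e^{F-N}.$$

Thus $|T|\le\ell^4V+\ell$ with high probability. Isolating $T$ costs $O(\ell^7V)$, so the stage ends with $F\le\ell^8V$. ∎

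### 3.3 Bounding the Cost of a Step

**Proposition 3.9.** *Suppose the conclusions of Proposition 3.8 hold for a stage with budget $V$. In any later model with $F\le\ell^{16}V$, a step of (IC) started from $\pi$ can be implemented in $\tilde O(n/V)$ expected operations. There is a further cost of $\tilde O(n^2)$ in total over any sequence of steps in these models.*

*Proof.* **Step 1: The data structure.** Store the pairs that overlap at the end of the stage. For each $k$, keep a list of its pairs $(k,j)$ in increasing order of $\tau_{kj}$. Also keep a search tree of those values $x_j$ in the list with $x_j<\tau_{kj}$. Keep the dual lists and trees as well. Initialization takes $\tilde O(n^2)$ operations. By duality we discuss only upward steps.

To advance the active element $k$, let $v$ be the minimum of four numbers: the target $s'$, the wall $b_k$, the height at which admissibility would fail, and the least value in the tree of $k$. Scan the list of $k$ while $\tau_{kj}\le v$, replacing $v$ by $\min(v,x_j)$ at each entry. An unscanned $j$ outside the tree has $x_j\ge\tau_{kj}>v$, so the final $v$ is the height at which $k$ stops. Every scanned threshold is at most this final $v$, because an entry that lowers $v$ is outside the tree and so has $x_j\ge\tau_{kj}$.

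Let $N^+(J)$ count the distinct $j$ for which some initially stored pair $(k,j)$ has $k$ active on $J$ at a height at least $\tau_{kj}$. Define $N^-(J)$ by duality.

If a step scans the same $j$ for two elements $k'\prec k$, delete the pair $(k',j)$ permanently. It is not a cover relation, and collisions occur only at cover relations. All deletions together cost $\tilde O(n^2)$. Apart from deletions, exploring $J$ costs $\tilde O(1+N^+(J)+c(J))$, where $c(J)$ is the number of collisions.

The trees are updated only if the move is accepted. The affected entries are found by scanning both lists of the moved elements, with the same deletion rule. This costs $\tilde O(1+N^+(J)+N^-(J)+c(J))$. By reversibility, accepted upward moves contribute the same amount to $\mathbb EN^-$ as accepted downward moves. It is therefore enough to bound $N^+(J)$ and $c(J)$ for upward explorations.

**Step 2: Scanned entries.** Choose one pair for each $j$ counted by $N^+(J)$, and group these pairs by $(h,t)$. Consider a group of size $d$. The lower elements of its pairs form a chain; let $k_1$ be the least. By (3.9), $k_1$ is active at a height above $t+h/5$. So at every height in $J\cap(t,t+h/5]$ the active element is $\preceq k_1$. By (P1), it carries $\psi^+_{h,t}$ with weight at least $w_*d$.

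If the starting height $s$ is at most $t+h/10$, this hinge contributes at least $w_*d(\frac1{25}-\frac1{100})$ to $\int_J\phi$. Otherwise (P1) applies to the starting element $i$, and the hinge contributes at least $w_*d/100$ to $U_i(x_i)$. Different groups use different hinges, so

$$N^+(J)\le\frac{100}{w_*}\Big(\int_J\phi+U_i(x_i)\Big).\tag{3.11}$$

**Step 3: Collisions.** At most $N^+(J)$ collisions $(k,j)$ occur at a height at least $\tau_{kj}$. Group the others by $(h,t')$, and consider a group of size $d$. Its last collision occurs below $t'-h/5$.

Suppose $J$ reaches the height $t'-h/10$. By the dual of (P1), the hinge $\psi^-_{h,t'}$ then contributes at least $3w_*d/100$ to $\int_J\phi$.

Otherwise $J$ ends in $[t'-h,\,t'-h/10)$, by (3.9). This leaves at most eight knots per resolution, hence $O(\ell)$ groups. Applying (P2) to the first and last collision of such a group gives $d\le3\ell n/V+1$. Therefore

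$$c(J)\le N^+(J)+\frac{100}{w_*}\int_J\phi+O(\ell^2n/V).\tag{3.12}$$

Take expectations in (3.11) and (3.12), using (2.1) and Proposition 3.4. The expected cost is

$$\tilde O\Big(\frac1{w_*}\Big(\sqrt{\frac Fn}+\frac Fn\Big)+\frac nV\Big)=\tilde O\Big(\frac nV\Big).\qquad∎$$

### 3.4 The Counting Algorithm

The full schedule runs stages with budgets $V=1,\ell^8,\ell^{16},\dots$ as long as $V\le n$, and then isolates all of $[n]$. By Proposition 3.8, each stage starts with $F\le V$.

There are $O(\ell)$ stages and isolations, and $O(\ell^3)$ tilts and cuts. Hence $\log(1/g)=O(\ell^2)$. A tilt in (S2) gives each element at most $16$ hinges $\psi^\pm_{h,t}$. Each has weight below $2\Lambda$, by the removal rule, and $\psi^\pm_{h,t}\le1$ between the element's walls. Together with Lemma 3.7, this verifies Assumption 2.1.

Call a schedule, or an initial part of one, *valid* if all the high-probability conclusions above hold. Each of its tilts has a known bound $\bar F$ on the resulting free energy.

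- In the first stage, $\bar F=\ell^8$. A step of (IC) takes $\tilde O(n)$ operations, by sorting the coordinates and scanning them in order.
- Afterward, $\bar F=\ell^{16}V$, where $V$ is the budget of the last completed stage. This also covers the final isolation, since then $V>n/\ell^8$. Proposition 3.9 applies.

In both cases a stationary step costs $\tilde O(n/\bar F)$ in expectation.

**Proposition 3.10** (Annealing). *Given a valid schedule ending in a model $(\pi,Z)$, a run of $\tilde O(n^2/\varepsilon^2)$ expected operations returns a point and a number. The law of the point is within total variation distance $\delta^{1/4}$ of $\pi$. With probability at least $0.97$, the number estimates $Z/Z_0$ with relative error at most $2\varepsilon/3$.*

*Proof.* Start with a sample from Fact 2.2. At a cut, keep the current point, and abort if it lies outside the new polytope.

Consider a tilt $W$ of a measure $\mu$. Put $\mu_\theta\propto e^{-\theta W}\mu$ and $\zeta(\theta)=\log\mu(e^{-\theta W})$, so that $-\zeta(1)\le\bar F$. Let

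$$M=\lceil10^3\ell^4\bar F/\varepsilon^2\rceil,\qquad N=2M\ell,\qquad\theta_p=(1+1/M)^{p-N}.$$

Since $\theta_0W\le\delta nB\le\sqrt\delta$, replacing $\mu$ by $\mu_{\theta_0}$ changes the law and the logarithm of the normalizer by at most $\sqrt\delta$. For $p=0,\dots,N-1$, perform one *block*:

- Record $Y_p=\theta_pW(X)/M$ at the current point $X$, rounded down to a multiple of $\sqrt\delta$.
- Take $\lceil4An\ell\rceil$ steps of the lazy version of (IC) for $\mu_{\theta_{p+1}}$.

Return the final point and the product of all $e^{-Y_p}$ over all tilts.

**Step 1: Independence and cost.** Suppose $X\sim\mu_{\theta_p}$ is independent of the earlier records. The event $\theta_pW>2\bar F$ has probability at most $e^{-\bar F}\le\delta$. Outside it, $\mu_{\theta_p}\le e^2\mu_{\theta_{p+1}}$. Split this part of the measure according to the at most $1/\delta$ values of $Y_p$. By Theorem 3.3, the block brings each piece within $L^1$ distance $e^2\delta^2$ of the multiple of $\mu_{\theta_{p+1}}$ with the same mass.

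Up to an error $O(\delta)$, the new point therefore has law $\mu_{\theta_{p+1}}$ and is independent of all records. Summing the errors, the records and the final point are jointly within $\delta^{1/4}$ of those obtained from independent exact samples.

Likewise, at every step the law of the point is at most $e^2$ times the stationary law, plus a measure of mass $\delta^{1/4}$. The latter contributes negligibly to the cost, because a step has polynomial worst-case cost. A tilt thus takes

$$\tilde O(\bar F/\varepsilon^2)\cdot\tilde O(n)\cdot\tilde O(n/\bar F)=\tilde O(n^2/\varepsilon^2)$$

expected operations. The three factors count the blocks, the steps per block, and the operations per step.

**Step 2: Accuracy.** For exact samples without rounding, $\mathbb Ee^{-Y_p}=e^{\zeta(\theta_{p+1})-\zeta(\theta_p)}$. By convexity of $\zeta$,

$$\sum_p\log\frac{\mathbb Ee^{-2Y_p}}{(\mathbb Ee^{-Y_p})^2}\le\sum_p\frac{\theta_p}M\big(\zeta'(\theta_{p+2})-\zeta'(\theta_p)\big)\le\frac2M\int_0^2\theta\zeta''(\theta)\,d\theta\le-\frac{2\zeta(2)}M\le\frac{4\bar F}M.$$

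There are at most $\ell^4$ tilts, so the product has relative variance at most $e^{\varepsilon^2/250}-1\le\varepsilon^2/200$. By Chebyshev's inequality, it lies within a factor $1\pm\varepsilon/2$ of its mean with probability at least $0.98$. The cuts, the replacements of $\mu$ by $\mu_{\theta_0}$, and the rounding together contribute a factor $1\pm\delta^{1/4}$. ∎

*Proof of Theorem 3.1.* Construct the schedule as in Section 3.2. Whenever a sample is required, obtain it from a fresh run of Proposition 3.10 through the schedule built so far. Only $O(\ell^4)$ samples are required. Coupling them one at a time with exact samples shows that the schedule is valid with probability at least $0.99$.

In the final model no pair overlaps, so

$$Z=\prod_i\int_{a_i}^{b_i}e^{-U_i}.$$

Each $U_i$ is piecewise quadratic with $\tilde O(1)$ pieces, so $Z$ is computed in $\tilde O(n)$ operations. One more run gives an estimate $\hat R$ of $Z/Z_0$, and we return $\hat e=n!\,Z/\hat R$. If $\hat R$ has relative error at most $2\varepsilon/3$, then $\hat e$ has relative error at most $\varepsilon$, because $\varepsilon\le1/4$.

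The expected work done while the schedule is valid is $\tilde O(n^2/\varepsilon^2)$. We stop the algorithm at $100$ times this bound. The success probability remains above $3/4$.

For the lower bound, compare the antichain with the poset whose only relation is $k\prec j$. Their counts are $n!$ and $n!/2$, so no answer is correct for both. The two executions agree until the pair $\{k,j\}$ is queried. On the antichain, each pair must therefore be queried with probability at least $1/2$. Summing over pairs gives $n(n-1)/4$. ∎

## 4 Related Work

**Linear extensions.** Polynomial-time approximation goes back to Dyer, Frieze and Kannan [10] and to Karzanov and Khachiyan [15]. Bubley and Dyer [7] reduced the sampling time to $O(n^3\log n)$. Banks, Garrabrant, Huber and Perizzolo [3] count in $\tilde O(n^3\log^2e(P)/\varepsilon^2)$ operations, which is $\tilde O(n^5/\varepsilon^2)$ in the worst case.

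The closest earlier work is Wang's analysis [23] of the random-to-random shuffle of Ayyer, Schilling and Thiéry [2]. Inserting that sampler into the usual product estimator gives $\tilde O(n^4/\varepsilon^2)$. Without walls or potentials, our lines are a continuous form of that shuffle, which is built on Schützenberger's promotion [20]. We claim no novelty for this case of Theorem 3.3. Wang's theorem enters our proof only through the initial sample.

**Volume computation.** Gaussian cooling [9], combined with the rounding algorithm of Liu, Peng, Stepin and Tang [17], estimates the volume of a general convex body with $\tilde O(n^3/\varepsilon^2)$ membership queries. The latter work also obtains a square-root gain from reflected kinetic dynamics. The variance calculation in Proposition 3.10 is standard annealing; compare [22]. The Gaussian observations in Lemma 3.7 are a discrete form of Eldan's stochastic localization [12].

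**Inertial sampling.** The Gaussian analysis in [13] identifies $2\sqrt m$ as the optimal friction, and our admissibility rule is a local analogue of that choice. Earlier ways to suppress diffusive motion include overrelaxation [1, 19] and lifting [18]. Event chains are due to Bernard, Krauth and Wilson [5]. Bounding relaxation times by solving a divergence equation follows Cao, Lu and Wang [8] and Eberle and Lörler [11]. Our thresholds play the role of the certificates in a kinetic data structure [4]. The new ingredient is the use of one square-root estimate both to control the probes and to pay for collision detection.

## 5 Conclusion

At fixed accuracy, approximately counting linear extensions has complexity $\tilde\Theta(n^2)$. Cooling increases the number of samples required, and inertia lowers the cost of each sample by the same factor, up to logarithms.

**Limitations and future work.** The hidden power of the logarithm is large, and we have not implemented the algorithm. The analysis counts real arithmetic operations and does not treat finite precision. We do not claim that the factor $\varepsilon^{-2}$ is optimal. The lower bound concerns access to the order relation, so it leaves open whether a poset given by a sparse Hasse diagram can be handled in subquadratic time.

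## References

1. S. L. Adler, Over-relaxation method for the Monte Carlo evaluation of the partition function for multiquadratic actions, *Phys. Rev. D* 23 (1981).
2. A. Ayyer, A. Schilling, N. M. Thiéry, Spectral gap for random-to-random shuffling on linear extensions, *Exp. Math.* 26 (2017).
3. J. Banks, S. Garrabrant, M. Huber, A. Perizzolo, Using TPA to count linear extensions, arXiv:1010.4981.
4. J. Basch, L. Guibas, J. Hershberger, Data structures for mobile data, *J. Algorithms* 31 (1999).
5. E. Bernard, W. Krauth, D. Wilson, Event-chain Monte Carlo algorithms for hard-sphere systems, *Phys. Rev. E* 80 (2009).
6. G. Brightwell, P. Winkler, Counting linear extensions, *Order* 8 (1991).
7. R. Bubley, M. Dyer, Faster random generation of linear extensions, *Discrete Math.* 201 (1999).
8. Y. Cao, J. Lu, L. Wang, On explicit $L^2$-convergence rate estimate for underdamped Langevin dynamics, *Arch. Ration. Mech. Anal.* 247 (2023).
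9. B. Cousins, S. Vempala, Gaussian cooling and $O^*(n^3)$ algorithms for volume and Gaussian volume, *SIAM J. Comput.* 47 (2018).
10. M. Dyer, A. Frieze, R. Kannan, A random polynomial-time algorithm for approximating the volume of convex bodies, *J. ACM* 38 (1991).
11. A. Eberle, F. Lörler, Non-reversible lifts of reversible diffusion processes and relaxation times, *Probab. Theory Related Fields* 194 (2026).
12. R. Eldan, Thin shell implies spectral gap up to polylog via a stochastic localization scheme, *Geom. Funct. Anal.* 23 (2013).
13. A. Falk, A. Habring, C. Griesbacher, T. Pock, Accelerated sampling with the inertial Langevin algorithm, arXiv:2510.06723.
14. P. Grisvard, *Elliptic Problems in Nonsmooth Domains*, Pitman, 1985.
15. A. Karzanov, L. Khachiyan, On the conductance of order Markov chains, *Order* 8 (1991).
16. A. Kolesnikov, E. Milman, Brascamp–Lieb-type inequalities on weighted Riemannian manifolds with boundary, *J. Geom. Anal.* 27 (2017).
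17. Y. P. Liu, R. Peng, A. Stepin, C. Tang, Near-optimal oracle bounds for isotropic rounding, arXiv:2610.06706.
18. P. Diaconis, S. Holmes, R. Neal, Analysis of a nonreversible Markov chain sampler, *Ann. Appl. Probab.* 10 (2000).
19. R. Neal, Suppressing random walks in Markov chain Monte Carlo using ordered overrelaxation, in *Learning in Graphical Models*, 1998.
20. M.-P. Schützenberger, Promotion des morphismes d'ensembles ordonnés, *Discrete Math.* 2 (1972).
21. R. Stanley, Two poset polytopes, *Discrete Comput. Geom.* 1 (1986).
22. D. Štefankovič, S. Vempala, E. Vigoda, Adaptive simulated annealing: a near-optimal connection between sampling and counting, *J. ACM* 56 (2009).
23. H. Wang, Optimal mixing of random-to-random shuffling on linear extensions, arXiv:2611.19829.

## Appendix A. Postponed Proofs

### A.1 Fact 2.3 on a Polytope

Take smooth convex bodies $K_p\downarrow K$ and mollifications $U_p$ of $U$. Extend $f$ by zero, and approximate it in $L^2$ by smooth $f_p$ with $\int_{K_p}f_pe^{-U_p}=0$. Solve the Neumann problem $-\Delta v_p+\nabla U_p\cdot\nabla v_p=f_p$ on $K_p$, and put $\omega_p=\nabla v_p$. The weighted Reilly formula [16] gives the claimed inequality for $\omega_p$, because its boundary term is nonnegative on a convex domain.

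The Poincaré inequality on bounded convex domains bounds $\|\omega_p\|_{L^2(K_p)}$ uniformly. A subsequence therefore converges to some $\omega$, weakly in $H^1(K)$ and strongly in $L^2(K)$. For smooth $\xi$, the identity

$$\int_{K_p}\omega_p\cdot\nabla\xi\,e^{-U_p}=\int_{K_p}f_p\,\xi\,e^{-U_p}$$

passes to the limit. This gives the equation and the zero normal trace. The inequality follows by lower semicontinuity, since $\nabla^2U_p\to\nabla^2U$ boundedly almost everywhere. ∎

### A.2 Proof of Lemma 3.6

**(1)** By the Dvoretzky–Kiefer–Wolfowitz inequality, the empirical distribution function is uniformly within $0.05$ of $H(\theta)=\pi(\Phi\le\theta)$ with probability at least $1-2\delta$. Assume this event. The function $H$ is log-concave by Prékopa's theorem.

If $\Phi$ is certified, then for $0<\theta<Q_1$,

$$0.3\ge H(\theta)\ge H(0)^{1-\theta/Q_3}H(Q_3)^{\theta/Q_3}\ge0.7\,H(0)^{1-\theta/Q_3}.$$

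Letting $\theta\uparrow Q_1$ gives $H(0)\le(3/7)^{2\ell}\le\delta$.

For the other claim, put $\sigma^2=\operatorname{Var}_\pi\Phi$. Both $\pi(\Phi\le Q_1)$ and $\pi(\Phi\ge Q_3)$ are at least $0.2$. Chebyshev's inequality gives

$$\pi(\Phi)-\sqrt5\,\sigma\le Q_1\le Q_3\le\pi(\Phi)+\sqrt5\,\sigma.$$

So $\pi(\Phi)>12\ell\sigma$ implies that $\Phi$ is certified.

**(2)** By Prékopa's theorem, the density $p$ of $x_k$ is a log-concave function times $e^{-\Lambda\psi^+_{h,t}}$. Thus $-\log p$ is convex, and it is $2\Lambda/h^2$-strongly convex on $[t,\infty)$. Let $z$ be the larger of $t$ and a mode of $p$.

For $x\ge z$, strong convexity gives $p(x+h/8)\le e^{-\Lambda/64}p(x)=\delta\,p(x)$. Integrating gives $\pi(x_k>z+h/8)\le\delta$.

The lower tail matters only if $z-h/8>t$. In that case $z$ is a mode, and $p(z-h/8)\le\delta\,p(z)$. Log-concavity extends this to $p(x-h/8)\le\delta\,p(x)$ for all $x\le z$. Integrating again bounds the lower tail by $\delta$.

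**(3)** Let $\operatorname{rk}(i)$ be the position of $i$ in some linear extension, and put $y_i=a_i+g\operatorname{rk}(i)/(n+1)$. Since $b_i\ge a_i+g$, we have $y\in K$. Also $y_j-y_k\ge g/(n+1)$ whenever $k\prec j$.

With $\lambda=\delta^3$, every point of $(1-\lambda)K+\lambda y$ has the required gaps. By convexity, $U((1-\lambda)x+\lambda y)\le U(x)+\lambda nB$. This set therefore has measure at least

$$(1-\lambda)^ne^{-\lambda nB}\ge1-\lambda n(1+B)\ge1-\delta^2.$$

**(4)** The function $S(y)=\pi(Y>y)$ is log-concave and $S(0)=1$. Hence

$$S(\eta\ell/\delta)\le S(\eta)^{\ell/\delta}\le(1-\delta)^{\ell/\delta}\le\delta.\qquad∎$$
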